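\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathbb A}\newcommand{\B}{\mathbb B}\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}\newcommand{\E}{\mathbb E}\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathbb I}\newcommand{\J}{\mathbb J}\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\SSS}{\mathbb S}\newcommand{\Z}{\mathbb Z}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\mem}{mem}\DeclareMathOperator{\stem}{stem}
\DeclareMathOperator{\cf}{cf}\DeclareMathOperator{\Add}{Add}\DeclareMathOperator{\Coll}{Coll}

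\title{The tree property on an uncountable interval of regular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, relative to large cardinals, $\aleph_{\omega^2}$ can be strong limit while every regular cardinal in the interval $[\aleph_2,\aleph_{\omega_1})$ has the tree property. The longest such interval known before ended at $\aleph_{\omega^2+3}$.
\end{abstract}

\maketitle

\section{Introduction}

A regular cardinal $\lambda$ has the \emph{tree property} if every $\lambda$-tree, meaning a tree of height $\lambda$ with levels of size less than $\lambda$, has a cofinal branch. The property holds at $\omega$ and fails at $\omega_1$. Foreman and Magidor asked whether it can hold at all larger regular cardinals at once. By a theorem of Specker, the tree property at $\lambda^{++}$ requires $2^\lambda>\lambda^+$. So a positive answer needs SCH to fail at every singular strong limit cardinal, and it is natural to look for long intervals which pass over such a cardinal.

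The following consistency results are closest to ours.
\begin{itemize}
\item Mitchell \cite{Mi} obtained the tree property at $\aleph_2$, Abraham \cite{Ab} at $\aleph_2$ and $\aleph_3$, and Cummings and Foreman \cite{CF} at every $\aleph_{n+2}$.
\item Magidor and Shelah \cite{MS}, and then Sinapova \cite{Si1}, obtained it at $\aleph_{\omega+1}$. Neeman \cite{Ne2} obtained it on $[\aleph_2,\aleph_{\omega+1}]$ and Unger \cite{Un3} on $[\aleph_2,\aleph_{\omega\cdot2})$. A preprint of Hayut \cite{Ha} concerns the cardinals below $\aleph_{\omega^2}$.
\item Golshani and Hayut \cite{GH} obtained it, under GCH, at any prescribed countable initial segment of the successors of singular cardinals. Adkisson \cite{Ad} recently did the same for the super tree property.
\item Starting from the forcing of Gitik and Sharon \cite{GS}, Neeman \cite{Ne1} combined the failure of SCH at $\kappa$ with the tree property at $\kappa^+$. Sinapova \cite{Si2} arranged $\kappa=\aleph_{\omega^2}$, and Sinapova and Unger \cite{SU} added the tree property at $\kappa^{++}$.
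\item Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{Six} obtained it at all regular cardinals in $[\aleph_2,\aleph_{\omega^2+3}]$, with $\aleph_{\omega^2}$ strong limit.
\end{itemize}

We extend the last result, using the same large cardinals as \cite{Six}. They are listed in Section \ref{sec:hyp}.

\begin{theorem}\label{main}
Relative to large cardinals, it is consistent that $\aleph_{\omega^2}$ is strong limit and every regular cardinal $\lambda$ with $\aleph_2\le\lambda<\aleph_{\omega_1}$ has the tree property.
\end{theorem}

The interval contains uncountably many successors of singular cardinals, so it also goes beyond the countable segments of \cite{GH}. The theorem does not answer the question of Foreman and Magidor. Our arguments for singular cardinals need cofinality $\omega$, so they give nothing at $\aleph_{\omega_1+1}$, and we pass over only one strong limit cardinal.

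The proof runs as follows.
\begin{itemize}
\item (Section \ref{sec:blocks}) We define \emph{blocks}, each of which gives the tree property at $\omega$ consecutive double successors. They are variants of the forcings of \cite{Ab,CF,Ne2}. We show that the tree property survives any further forcing which has few stems.
\item (Section \ref{sec:sing}) For a limit $\nu$ of $\omega$ supercompact cardinals, we find $\rho$ such that a wide class of forcings making $\rho^+=\aleph_1$ give the tree property at $\nu^+$. The idea of varying $\rho$ is from \cite{Si1,Ne2}. What is new is the class, which allows Prikry forcing and club shooting below $\nu$.
\item (Section \ref{sec:hyp}) As in \cite{GH}, we fix a ladder in each $\nu$ and find one $\rho$ which works for stationarily many $\nu$. We then use finite conditions to add a closed $\omega_1$-sequence of such $\nu$, containing a tail of each relevant ladder. This step is what gives an uncountable interval.
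\item (Sections \ref{sec:prep} and \ref{sec:prikry}) We define a preparation and a diagonal Prikry forcing with interleaved blocks. The design follows \cite{GS,SU,Six}.
\item (Section \ref{sec:final}) We verify the tree property in the final model.
\end{itemize}
Since our forcing differs from that of \cite{Six}, we give the whole construction.

We write $q\le p$ when $q$ is stronger than $p$. Posets may be preorders. A poset is \emph{$<\chi$-closed} if decreasing sequences of length less than $\chi$ have lower bounds. It is \emph{$<\chi$-complete} if it has a top element and every directed subset of size less than $\chi$ has a greatest lower bound. ``Sequence'' means a sequence of ordinals, or of elements of the smaller model under discussion. We write $p\wedge q\Vdash\varphi$ if every common extension of $p$ and $q$ forces $\varphi$. We use Easton's lemma freely: if $\PP$ is $\chi$-cc and $\Q$ is $<\chi$-closed, then $\PP$ is $\chi$-cc in $V[\Q]$ and $\Q$ adds no $<\chi$-sequences to $V[\PP]$.

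\section{Preliminaries}

\subsection{Branch lemmas}

A \emph{node} is a pair $(\alpha,\xi)$ of ordinals, and $\alpha$ is its \emph{level}. A \emph{tree order} is a transitive relation on nodes which raises levels, and in which the predecessors of each node form a chain. It may skip levels. A \emph{branch} is a downward closed chain. We assume that level $\alpha$ of a $\mu^+$-tree is a subset of $\{\alpha\}\times\mu$ containing $(\alpha,0)$.

\begin{fact}\label{branch}
Let $\chi$ be regular and uncountable.
\begin{enumerate}
\item \cite{Un2} If $\PP\times\PP$ is $\chi$-cc, then $\PP$ adds no new cofinal branch to a tree order whose height has cofinality at least $\chi$.
\item A $\chi$-cc poset adds no new cofinal branch to a tree of regular height greater than $\chi$.
\item \cite[Lemma 6]{Un1} Let $\lambda>\chi$ be regular, let $2^\eps\ge\lambda$ for some $\eps<\chi$, and let $\F$ be $<\chi$-closed. If $W$ is a $\chi$-cc extension of $V$, then forcing with $\F$ over $W$ adds no new cofinal branch to a $\lambda$-tree in $W$.
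\item \cite[Section 2.1]{Six} If $\PP$ is $\chi$-cc, $\cf(\lambda)\ge\chi$ and $p_\alpha\in\PP$ for $\alpha<\lambda$, then some condition forces that $p_\alpha$ is in the generic filter for unboundedly many $\alpha$.
\end{enumerate}
\end{fact}

Item (2) is classical. The possible nodes of a new branch would form an everywhere splitting tree with levels of size less than $\chi$, in which each node has extensions on all higher levels. But such a tree has $\chi$ nodes on a suitable level of cofinality $\chi$.

\subsection{Stems and another branch lemma}

A poset $\SSS$ is \emph{$\sigma$-stemmed} if each condition has a \emph{stem}, there are at most $\sigma$ stems, and countably many conditions with the same stem always have a lower bound with that stem. Such a poset is $\sigma^+$-cc in every outer model. Any poset of size $\sigma$ is $\sigma$-stemmed. Given an $\SSS$-name for a tree and a stem $h$, let $x<_hy$ mean that some condition with stem $h$ forces $x<y$. This is a tree order.

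The next lemma is a common generalisation of lemmas in \cite{MS}, \cite{SU} and \cite[Section 2.5]{Six}, and the proof is modelled on the last of these.

\begin{lemma}\label{stembranch}
Let $\nu$ be singular of cofinality $\omega$, let $\sigma\le\nu$, and let $\SSS$ be $\sigma$-stemmed. Let $\R$ be countably closed, add no $\sigma$-sequences, and keep $\nu^+$ regular. If $T\in V[\SSS]$ is a $\nu^+$-tree, then every cofinal branch of $T$ in $V[\SSS\times\R]$ lies in $V[\SSS]$.
\end{lemma}

\begin{proof}
Work below a condition forcing that $\dot b$ is a cofinal branch. Let $B(h,r)$ be the set of $x$ such that $(p,r)\Vdash x\in\dot b$ for some $p$ with stem $h$. In $V[\R]$ let $B_h$ be the union of the $B(h,r)$ for $r$ in the generic filter. It is a $<_h$-chain. Say that $r$ \emph{splits at $h$} if there are $r_0,r_1\le r$ and $x_i\in B(h,r_i)$ such that some condition with stem $h$ forces $x_0\perp x_1$.

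We claim that if $r$ forces $B_h$ to be unbounded, then some extension of $r$ does not split at $h$. Suppose otherwise. We first show that for all $r'\le r$ and $\chi<\nu$ there are $(p_i,r_i,v_i)$ for $i<\chi$ such that
\[
\stem(p_i)=h,\quad r_i\le r',\quad (p_i,r_i)\Vdash v_i\in\dot b,\quad p_i\wedge p_j\Vdash v_i\perp v_j\ \ (i\ne j).
\]
Force below $r'$. By density, for each $u\in B_h$ there are $u'\in B_h$, $r''\le r'$ and $v\in B(h,r'')$ such that a condition with stem $h$ forces $u<u'$, $u<v$ and $u'\perp v$. Choose $\chi$ such triples $(u,u',v)$, each lying on levels above the earlier ones, and choose $y\in B_h$ above them all. Each triple has the following property, which is defined in $V$: there are $p$ with stem $h$ and $r''\le r'$ such that $(p,r'')\Vdash v\in\dot b$ and $p$ forces $u<u'<y$, $u<v$ and $u'\perp v$. By always taking a triple with this property whose top level is as low as possible, we find such a sequence $(u_i,u_i',v_i)_{i<\chi}$ in $V$. Let $p_i,r_i$ be witnesses. For $i<j$, $p_i\wedge p_j$ forces $u_i'<u_j<v_j$ and $u_i'\perp v_i$, and hence $v_i\perp v_j$.

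Fix $\langle\chi_n\rangle$ increasing and cofinal in $\nu$. Choose $(p_t,r_t,v_t)$ for nonempty $t\in\bigcup_n\prod_{i<n}\chi_i$, so that the immediate successors of $t$ form a family as above with $r'=r_t$, where $r_\emptyset=r$. Let $\gamma<\nu^+$ be above the levels of all the $v_t$. For $f\in\prod_n\chi_n$ choose $(p_f,r_f)$ below every $(p_{f\rest n},r_{f\rest n})$ and deciding the node of $\dot b$ on level $\gamma$. There are more than $\nu$ functions, so some $f\ne g$ give the same node, and $\stem(p_f)=\stem(p_g)$. If $n$ is least with $f\rest n\ne g\rest n$, a common extension of $p_f$ and $p_g$ forces $v_{f\rest n}$ and $v_{g\rest n}$ to be incomparable and to lie below that node. This contradiction proves the claim.

Since $\R$ adds no $\sigma$-sequences, there are $r^*$ in the generic filter and $\gamma<\nu^+$ such that for each $h$, either $r^*$ does not split at $h$ or $r^*$ forces $B_h$ to lie below level $\gamma$. In $V[\SSS]$ consider the nodes $x$ above level $\gamma$ such that $(p,r)\Vdash x\in\dot b$ for some $p$ in the generic filter and some $r\le r^*$. They include a tail of $b$. If two of them were incomparable, a single $p$ would force this and serve for both, and $r^*$ would violate its defining property at $\stem(p)$. So they form a chain, and $b\in V[\SSS]$.
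\end{proof}

\subsection{Systems}

Let $I\subseteq\lambda$ be unbounded. A \emph{system of width $\sigma$} on $I$ is a family $\langle<_s:s\in\Sigma\rangle$ of at most $\sigma$ tree orders on a subset of $I\times\sigma$, such that any two levels in $I$ contain nodes related by some $<_s$. Say that $\PP$ \emph{has $\chi$ copies} if some forcing adds $\chi$ mutually generic filters for $\PP$, keeps $\chi$ regular, and forces $\cf(\lambda)>\chi$.

\begin{fact}[Neeman {\cite[Remark 3.4]{Ne2}}, see {\cite[Section 2.3]{Six}}]\label{narrow}
Let $\lambda=\nu^+$ and $\sigma<\chi<\nu$ with $\chi$ regular, and fix a system of width $\sigma$ on $I$. Suppose that $\PP$ has $\chi$ copies and adds at most $\sigma$ branches, each through one of the orders, which together meet every level in $I$. Then one of these branches is cofinal and lies in $V$.
\end{fact}

A \emph{$\sigma$-ultrafilter on $I$ over $W$} is an ultrafilter on $P(I)^W$, possibly in an outer model, which contains the tails of $I$ and is closed under intersections of $\sigma$-sequences from $W$. One on $\lambda$ transfers to any unbounded $I\in W$. Given such a $\mathcal U$, a tree order $<_s$ in $W$, and a sequence in $W$ of nodes $t_\beta$ on the levels $\beta\in I$, the set
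\[
b_s=\{x:\{\beta:x<_st_\beta\}\in\mathcal U\}
\]
is a branch. For a system of width $\sigma$, the branches obtained from $t_\beta=(\beta,\zeta)$ for $\zeta<\sigma$ meet every level in $I$. This gives:

\begin{corollary}\label{nsp}
Let $\lambda,\sigma,\chi$ be as in Fact \ref{narrow}. If $\PP$ has $\chi$ copies and adds a $\sigma$-ultrafilter on $\lambda$ over $V$, then every system of width $\sigma$ has an order with a cofinal branch in $V$.
\end{corollary}

The following lemma isolates the method of possible values from \cite{Ne1,Si2,Six}.

\begin{lemma}\label{core}
Let $W\subseteq W'$ have the same $<\chi$-sequences, where $\chi\le\lambda$ are regular in $W$. In $W$ fix $I$, nodes $t_\beta$, and tree orders $<_s$ of height $\lambda$ for $s\in\Sigma$, where $|\Sigma|<\chi$. Suppose that $\A\times\A$ is $\chi$-cc in $W'$, that $\A$ adds a $|\Sigma|$-ultrafilter on $I$ over $W$, and that some condition forces $b_h$ to be cofinal.

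Then in $W'$ there are branches $B_s$ of $<_s$, each empty or cofinal, and $x_0\in B_h$, such that $B_h$ is a possible value of $b_h$ and the following holds. For every $x\in B_h$ above $x_0$ there is $\beta$ such that $x_0,x<_ht_\beta$ and
\[
x_0,x<_st_\beta\implies x\in B_s\qquad(s\in\Sigma).
\]
\end{lemma}

\begin{proof}
In $W'$ we have $\cf(\lambda)\ge\chi$, so by Fact \ref{branch}(1) every cofinal $b_s$ lies in $W'$. Each $b_s$ has fewer than $\chi$ possible cofinal values. So there is $\gamma<\lambda$ such that every bounded $b_s$ is forced to lie below level $\gamma$, and distinct cofinal values of the same $b_s$ are disjoint above level $\gamma$. Fix a cofinal value $B_h$ of $b_h$ and $x_0\in B_h$ above level $\gamma$. Let $B_s$ be the possible value of $b_s$ which contains $x_0$, or $\emptyset$ if there is none.

Given $x$, the set $S=\{s:x\notin B_s\}$ lies in $W$. Force so that $b_h=B_h$. For $s\in S$ we do not have both $x_0,x\in b_s$. So for $\mathcal U$-many $\beta$ we have $x_0,x<_ht_\beta$, while $x_0,x<_st_\beta$ fails for all $s\in S$.
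\end{proof}

\subsection{Iterations with memory and term forcing}

We combine Shelah's idea of iterating with restricted memory and Laver's term forcing. An \emph{iteration with memory} has a well-founded partially ordered set $D$ of \emph{coordinates}. The set of predecessors of $\xi$ is its \emph{memory} $\mem(\xi)$. A set of coordinates is \emph{initial} if it is downward closed. Each $\xi$ has a regular \emph{type} $t(\xi)$, and $t(\eta)\le t(\xi)$ for $\eta\in\mem(\xi)$. A set $d\subseteq D$ is \emph{thin} if $|\{\xi\in d:t(\xi)\le\gamma\}|<\gamma$ for every regular $\gamma$.

By recursion, each $\xi$ has an \emph{iterand}, which is a $\PP_{\mem(\xi)}$-name for a $<t(\xi)$-complete poset. Let $\C_\xi$ be the poset of names for its elements, ordered by what the trivial condition forces. It is $<t(\xi)$-complete. Let $\C_Z$ be the product of the $\C_\xi$ for $\xi\in Z$, with thin supports. For initial $X$, the poset $\PP_X$ has the same conditions as $\C_X$, with
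\[
q\le p\iff q\rest\mem(\xi)\Vdash q(\xi)\le p(\xi)\text{ for all }\xi\in X.
\]
Let $\PP=\PP_D$. A generic filter $G$ for $\PP$ induces generic filters $G_X$ for the $\PP_X$. Subscripts $<\chi$ and $\ge\chi$ select the coordinates of those types. We call $\xi$ a \emph{Cohen coordinate} if its iterand is $\Add(t(\xi),1)$, the poset of partial functions from $t(\xi)$ to $t(\xi)$ of size less than $t(\xi)$.

Let $X\subseteq D\setminus Z$ with both of these sets initial. To \emph{refine $Z$ over $X$} is to replace the memory of each $\xi\in Z$ by $\mem(\xi)\cap X$, and its iterand by the term forcing as computed in $V[G_{\mem(\xi)\cap X}]$. The result $\PP'$ is an iteration with memory which has the same conditions and the same $\C_\xi$. The identity projects $\PP'$ onto $\PP$, by \emph{mixing}: if $q\le p$, let $q'(\xi)$ name $q(\xi)$ when $q(\xi)\le p(\xi)$ and name $p(\xi)$ otherwise. Then $q'$ is equivalent to $q$ in $\PP$, and lies below $p$ in $\C_D$. In particular $\PP$ is a projection of $\PP_X\times\C_{D\setminus X}$.

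A \emph{cut} is an inaccessible $\chi$ such that the types below $\chi$ are bounded in $\chi$, and $|\C_\xi|<\chi$ whenever $t(\xi)<\chi$. We also count $\omega_1$ as a cut if all coordinates of type $\omega$ are Cohen coordinates with empty memory.

\begin{lemma}\label{cuts}
Let $\chi$ be a cut. Then $\C_{<\chi}$ and $\PP_{<\chi}$ are $\chi$-cc, even after forcing with $\C_{\ge\chi}$. Every $<\chi$-sequence in $V[G]$ lies in $V[G_{<\chi}]$, and $\chi$ is regular in $V[G]$. If $\nu$ is a limit of cuts and $\cf(\nu)=\omega$, then $\nu^+$ is regular in $V[G]$ and every $\nu$-sequence in $V[G]$ lies in $V[G_{<\nu}]$.
\end{lemma}

\begin{proof}
The $\Delta$-system lemma shows that $\C_{<\chi}$ is $\chi$-cc, and $\C_{\ge\chi}$ is $<\chi$-closed. Apply Easton's lemma. For the last part, a cofinal sequence in $\nu^+$ of length less than $\nu$ would lie in a $\chi$-cc extension for some $\chi<\nu$. A $\nu$-sequence is a union of $\omega$ shorter ones, and an $\omega$-sequence of names for these lies in $V[G_{<\nu}]$.
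\end{proof}

Suppose that $X\subseteq\mem(\xi)$ for all $\xi\in Z$. Then $\PP'=\PP_{D\setminus Z}*\B$, where $\B\in V[G_X]$ is $\C_Z$ ordered by what conditions in $G_X$ force. The quotient of $\PP'$ over $G$ is $\R=G\cap\C_Z$, with the order of $\B$.

\begin{lemma}\label{quot}
In this situation let $\chi$ be a cut, and let all types in $Z$ be at least $\chi$. Then $\B$ is $<\chi$-complete in $V[G_X]$. If $V[G]$ and $V[G_X]$ have the same $<\chi$-sequences, then $\R$ is $<\chi$-closed in $V[G]$.
\end{lemma}

\begin{proof}
A family of fewer than $\chi$ conditions in $V[G_X]$ lies in a $\chi$-cc extension of $V$, so its supports are covered by a thin set in $V$. At each coordinate of this set take a name for the greatest lower bound. This is possible because $X\subseteq\mem(\xi)$. If the family is a decreasing sequence in $\R$, then at each coordinate the greatest lower bound is in the generic filter for the iterand. So the resulting condition is in $G$.
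\end{proof}

\section{Blocks and their indestructibility}\label{sec:blocks}

\subsection{The basic forcing}

A \emph{ladder} is an increasing $\omega$-sequence of supercompact cardinals. A \emph{block} is a set of coordinates determined by the following data:
\begin{itemize}
\item a regular uncountable $\mu_1$, and a ladder $\mu_2<\mu_3<\cdots$ above it, with a Laver function \cite{La} for each entry;
\item a regular $\eps_0<\mu_1$ (for $k\ge1$ we let $\eps_k$ be the least inaccessible above $\mu_k$);
\item an initial set $X_0$, the \emph{base}, with types below $\mu_1$ and $|\PP_{X_0}|<\eps_1$;
\item an initial set $X_0'\subseteq X_0$ with types at most $\eps_0$.
\end{itemize}
\emph{Level $k$} of the block has two coordinates $a_\alpha,u_\alpha$ for each $\alpha\in[\mu_{k+1},\mu_{k+2})$. We call $\alpha$ their \emph{index}. Let $X_\alpha$ consist of $X_0$ and all $a_\beta,u_\beta$ with $\beta<\alpha$.
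\begin{itemize}
\item $a_\alpha$ is a Cohen coordinate of type $\eps_k$. Its memory is $X_0'$ if $k=0$, and $X_{\mu_k}$ if $k\ge1$.
\item $u_\alpha$ has type $\mu_{k+1}$ and memory $X_\alpha$. Let $\ell$ be the Laver function for $\mu_{k+2}$. The iterand is $\ell(\alpha)$ if $\alpha$ is a limit ordinal and $\ell(\alpha)$ is a $\PP_{X_\alpha}$-name for a $<\mu_{k+1}$-complete poset. Otherwise it is $\Coll(\mu_{k+1},\alpha)$.
\end{itemize}
Level $k$ collapses the cardinals strictly between $\mu_{k+1}$ and $\mu_{k+2}$, and forces $2^{\eps_k}\ge\mu_{k+2}$.

\subsection{Indestructibility results}

Let $\PP$ be an iteration with memory which contains the levels up to $k$ of a block, and let $W=V[G]$. Put $\mu=\mu_{k+1}$, $\lambda=\mu_{k+2}$ and $X=X_\lambda$. Let $A$ be the set of the $a_\alpha$ of level $k+1$, let $Z$ be the set of coordinates of type at least $\lambda$, and let $X^+=X\cup A\cup Z$. We assume:
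\begin{itemize}
\item[(H1)] $\lambda$ is a cut, and $X\subseteq\mem(\xi)\subseteq X^+$ for all $\xi\in Z$.
\item[(H2)] There is an initial $D_0\supseteq X_\mu$ of size less than $\lambda$ such that each coordinate of type less than $\lambda$ outside $D_0$ is either a $u_\alpha$ of level $k$, or a Cohen coordinate with memory contained in $D_0$.
\item[(H3)] $\chi_0$ is a cut with $\eps_k<\chi_0\le\mu$. Either $\chi=\chi_0$, or else $\chi=\mu=\nu^+$, where $\nu$ is a limit of cuts, $\cf(\nu)=\omega$, and no coordinate outside $X^+$ has type in $[\chi_0,\mu)$.
\end{itemize}

\begin{lemma}\label{embed}
Let $\lambda^*\ge\lambda$ be regular in $W$. There are $\A_0,\A_1,\F\in W$ with the following properties.
\begin{enumerate}
\item $\A_0\times\A_1\times\F$ adds an ultrafilter which is a $\sigma$-ultrafilter on $\lambda^*$ over $W$ for every $\sigma<\lambda$.
\item $\A_0$ and $\A_1$ consist of additional Cohen coordinates, with types below $\chi_0$ and in $[\chi_0,\lambda)$ respectively. Adding any number of copies of them to $\PP$ preserves all cuts.
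\item Let $\A_i^*$ be a thin product of copies of $\A_i$. There are a generic extension $W^+$ of $W[\A_1^*]$ and a model $W_0\subseteq W^+$ such that: $W^+$ and $W$ have the same $<\chi$-sequences; in $W_0$, $\F$ is $<\chi$-closed and $2^{\eps_k}\ge\lambda$; and $W^+[\A_0^*]$ is a $\chi$-cc extension of $W_0$ in which all cuts are regular.
\item If $\chi'<\chi$ is a cut, then $\A_0\times\A_1\times\F$ has $\chi'$ copies, with respect to $\lambda^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Refine $Z$ over $X$ to get $\PP'$, $\B$ and $\R$. By Lemma \ref{quot}, $\B$ is $<\lambda$-complete in $V[G_X]$. Choose $j:V\to M$ with critical point $\lambda$, witnessing a degree of supercompactness far above $\lambda^*$ and $|\PP|$, such that $j(\ell)(\lambda)$ is a name for $\B$. By (H1) and (H2), the coordinates of $j(\PP')$ fall into four classes:
\begin{itemize}
\item[(a)] The $j(\xi)$ with $t(\xi)<\lambda$. They form a copy of $\PP_{<\lambda}$, because their memories and term posets have size less than $\lambda$.
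\item[(b)] $u_\lambda$, which has memory $X$ and iterand $\B$.
\item[(c)] New Cohen coordinates with memory in $D_0$. They make up $\A_0\times\A_1$. Their types and memories already occur among the Cohen coordinates of $\PP$, so (2) holds.
\item[(d)] The $u_\alpha$ with $\lambda<\alpha<j(\lambda)$, and the coordinates in $j(Z)$.
\end{itemize}
Use $G_{<\lambda}$ for (a). Force with $\R$ to get $H$ which is $\B$-generic over $V[G_{<\lambda}]$, and use it for (b). Refining (d) over $X\cup\{u_\lambda\}$ gives a poset $\B'\in M[G_X][H]$. The set $j[H]$ is directed in $\B'$, has size less than $j(\lambda)$ and is supported on $j(Z)$, so it has a lower bound. Let $\F$ be $\R$ followed by $\B'$ below this bound. After forcing with $\A_0\times\A_1\times\F$ we can lift $j$ to $V[G_{<\lambda}][H]\supseteq W$. The set of $S\subseteq\lambda^*$ in $W$ with $\sup j[\lambda^*]\in j(S)$ witnesses (1).

Let $\chi'\le\mu$ be any cut. The coordinates in $X^+\setminus X$ have type at least $\mu$, so $V[G_{X^+}][H]$ and $V[G_X]$ have the same $<\chi'$-sequences. By Lemma \ref{quot}, applied in $V$ to $\R$ and in $M$ to $\B'$, the poset $\F$ is $<\chi'$-closed in $V[G_{X^+}]$. So in either case of (H3) it is $<\chi$-closed there.

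Now add $\A_1^*$ to the iteration, let $J$ be the set of coordinates outside $X^+$ with type at least $\chi_0$, and refine $J$ over $\emptyset$. Let $W^+$ be the resulting extension of $W[\A_1^*]$, and $W_0$ the submodel given by $X^+\cup J$. All types in $J$ are at least $\chi$. So by Lemma \ref{cuts}, $W_0$ has the same $<\chi$-sequences as $V[G_{X^+}]$, and $W^+$ has the same ones as $W$. The remaining coordinates, including those of $\A_0^*$, have type less than $\chi_0$. By Lemma \ref{cuts} they give a $\chi_0$-cc extension of $W_0$. This proves (3).

For (4), force with thin products $\A_0^*,\A_1^*$ of $\chi'$ copies, and with the full support power $\F^{\chi'}$ as computed in $V[G_{X^+}]$. By (3) and Easton's lemma, every $<\chi$-sequence in this extension lies in $W^+[\A_0^*]$. There $\chi'$ is regular and $\cf(\lambda^*)\ge\chi$.
\end{proof}

\begin{theorem}\label{double}
Assume (H1)--(H3). If $\SSS\in W$ is $\sigma$-stemmed and $\sigma<\chi$, then $\SSS$ forces over $W$ that $\lambda$ has the tree property.
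\end{theorem}

\begin{proof}
Work below an arbitrary condition, and let $\dot T$ name a $\lambda$-tree. Apply Lemma \ref{embed} with $\lambda^*=\lambda$, and let $W'=W[\A_1\times\F]$. By (3) and Easton's lemma, $W'$ has the same $<\chi$-sequences as $W$, and $\A_0\times\A_0$ is $\chi$-cc in $W'$.

Let $t_\beta=(\beta,0)$. For $\alpha<\beta$ there are a stem $h$ and a node $x$ on level $\alpha$ with $x<_ht_\beta$. For each $\alpha$ there are fewer than $\lambda$ such pairs, so the branches $b_h$ meet every level, and one of them is cofinal. Take $h$, $B_s$ and $x_0$ from Lemma \ref{core}. For $x\in B_h$ above $x_0$, take $\beta$ as in that lemma and choose $p_x$ with stem $h$ forcing $x_0,x<t_\beta$. Then $x\in B_{\stem(q)}$ for every $q\le p_x$. If $q\le p_x,p_y$, then $x$ and $y$ are comparable under $<_{\stem(q)}$, so $q$ does not force $x\perp y$. Thus $p_x\wedge p_y$ forces that $x$ and $y$ are comparable. By Fact \ref{branch}(4) there is $g$ which is $\SSS$-generic over $W'$ such that $T$ has a cofinal branch $b\in W'[g]$.

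Take $W^+$ as in (3) for $\A_1^*=\A_1$, generically over $W'[g]$. Since $W^+[g]$ is a $\chi$-cc extension of $W_0$, Fact \ref{branch}(3) gives $b\in W^+[g]$. By mutual genericity $b\in W[\A_1][g]$. Finally $\A_1\times\A_1$ is $\lambda$-cc in $W$ by (2) and Lemma \ref{cuts}. It remains so in $W[g]$, because $\SSS$ is $\sigma^+$-cc in every outer model. So $b\in W[g]$ by Fact \ref{branch}(1).
\end{proof}

\section{Successors of singular cardinals}\label{sec:sing}

Fix a supercompact cardinal $\theta$. In this section $\rho$ is an infinite cardinal below $\theta$, and $\langle\eta_m\rangle$ is a ladder above $\theta$ with supremum $\nu$.

\begin{definition}
A poset $\E$ is \emph{$\rho$-admissible} if for every $e\in\E$ and all names $\dot n_\alpha$ $(\alpha<\rho^+)$ for natural numbers, some $<\rho^+$-complete poset adds an unbounded $I\subseteq\rho^+$ with the following property. There is $n$ such that for all $\alpha,\beta\in I$, some extension of $e$ forces $\dot n_\alpha=\dot n_\beta=n$.
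\end{definition}

Admissibility passes to projections. A $\rho$-admissible poset cannot add an injection from $\rho^+$ into $\omega$.

\begin{definition}
A \emph{$\rho$-configuration} for $\langle\eta_m\rangle$ consists of an iteration with memory $\PP$, an initial set $X$ and a $\PP_X$-name $\dot\SSS$ for a poset, such that with $\E=\PP_X*\dot\SSS$:
\begin{itemize}
\item[(C1)] $|\E|<\nu$.
\item[(C2)] All types outside $X$ exceed $\theta$, and every $\eta_m$ is a cut for the product $\C_{D\setminus X}$.
\item[(C3)] $\E$ projects onto a $\rho$-admissible $\E'$ such that every subset of $\rho^+$ added by $\PP*\dot\SSS$ lies in the extension by $\E'$.
\end{itemize}
The ladder is \emph{$\rho$-good} if for every $\rho$-configuration, $\PP*\dot\SSS$ forces the tree property at $\nu^+$.
\end{definition}

Note that $\PP*\dot\SSS$ is a projection of $\E\times\C_{D\setminus X}$, so it preserves $\nu$ and $\nu^+$.

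\begin{theorem}\label{singular}
If the supercompactness of $\theta$ and of each $\eta_m$ is indestructible under directed closed forcing in the sense of \cite{La}, then $\langle\eta_m\rangle$ is $\rho$-good for some $\rho<\theta$.
\end{theorem}

\begin{proof}
Suppose not. For each $\rho$ fix a $\rho$-configuration, with posets $\E_\rho$ and $\C_\rho=\C_{D\setminus X}$, and a name $\dot T_\rho$ for a $\nu^+$-tree with no cofinal branch. Restricting the iterands, we may assume that the trivial condition forces this. Let $\C=\prod_\rho\C_\rho$ with full support. This is a thin product, its types exceed $\theta$, and every $\eta_m$ is a cut for it. Let $H$ be $\C$-generic. In $V[H]$ each $\dot T_\rho$ is an $\E_\rho$-name. For $e\in\E_\rho$ let $x<_{\rho,e}y$ mean that $e$ forces $x<y$ in $\dot T_\rho$.

\emph{Step 1: a narrow system.} Let $j:V[H]\to N=N_0[j(H)]$ witness that $\theta$ is $\nu^+$-supercompact. Since $j(\C)$ is $<j(\theta)$-closed in $N_0$, the model $N_0$ is closed under $\nu^+$-sequences in $V[H]$. Let $\E^*$ and $\dot T^*$ be the objects with index $\rho=\nu$ in the image of our sequence of counterexamples. For $\alpha<\nu^+$, let $\dot n_\alpha$ name the least $n$ such that the predecessor of $(\sup j[\nu^+],0)$ on level $j(\alpha)$ of $T^*$ has second coordinate below $j(\eta_n)$.

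The sequence $\langle n_\alpha\rangle$ is computed from $T^*$ and $j[\nu^+]\in N_0$. So by (C3), some $e\in\E^*$ forces over $N$ that it is the value of a certain name in $N_0$ for the admissible projection of $\E^*$. Admissibility gives a poset $\D$ which is $<\nu^+$-complete in $N_0$, and hence in $V[H]$. Let $\D'\in V$ be the term forcing for $\D$ over $\C$, and let $\C^\sharp=\C\times\D'$. This is again a thin product for which every $\eta_m$ is a cut.

In its extension $V[H^\sharp]$ we get $n$ and an unbounded $I\subseteq\nu^+$ such that for $\alpha<\beta$ in $I$, some condition in $\E^*$ forces $n_\alpha=n_\beta=n$. We may extend that condition to decide both predecessors. Increase $n$ so that $|\E^*|<j(\eta_n)$. By elementarity, the orders $<_{\rho,e}$ with $|\E_\rho|<\eta_n$, restricted to $I\times\eta_n$, form a system of width $\eta_n$.

\emph{Step 2: a branch.} Let $\lambda=\eta_{n+3}$. In $V[H^\sharp_{\ge\lambda}]$ take $i$ witnessing that $\lambda$ is $\nu^+$-supercompact. Then $i(\C^\sharp_{<\lambda})\cong\C^\sharp_{<\lambda}\times\C^*$, where $\C^*$ is the thin product of the new coordinates. Forcing with $\C^*$ lifts $i$, and so adds an $\eta_n$-ultrafilter on $\nu^+$ over $V[H^\sharp]$. Both $\eta_{n+1}$ and $\eta_{n+2}$ are cuts for the thin product of $\C^\sharp_{<\lambda}$ with $\eta_{n+1}$ copies of $\C^*$. By Lemma \ref{cuts}, $\C^*$ has $\eta_{n+1}$ copies over $V[H^\sharp]$. Corollary \ref{nsp} gives a cofinal branch through some $<_{\rho,e}$. So $T_\rho$ has a cofinal branch $b$ in some extension $V[g\times H^\sharp]$ by $\E_\rho\times\C^\sharp$.

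\emph{Step 3: pulling back the branch.} Drop the subscript $\rho$. Let $G$ be the induced generic filter for $\PP*\dot\SSS$. We show $b\in V[G]$, which is a contradiction. Let $\preceq$ be the preorder on $\E\times\C^\sharp$ pulled back from $\PP*\dot\SSS$. It ignores the factors other than $\C_\rho$. Fix $m$ with $|\E|<\eta_m$, and split $\C^\sharp$ at type $\eta_m$ as $\C^0\times\C^1$, with generic filters $H^0$ and $H^1$. In $V'=V[H^0]$ the poset $\C^1$ is countably closed, adds no $|\E|$-sequences and preserves $\nu^+$.

For $e\in\E$ and $c,d\in\C^1$, let $d\le_ec$ if $(e,l,d)\preceq(e,l,c)$ for some $l\in H^0$. By mixing, the identity projects $\C^1$ onto $(\C^1,\le_e)$. Let $H_e$ be the $\le_e$-upward closure of $H^1$. The quotient $\R_e$ is $H_e$ with the original order. It is countably closed in $V'[H_e]$. Indeed, if $\langle c_k\rangle$ is decreasing in $\R_e$ with greatest lower bound $c\in\C^1$, there are $d\in H^1$ and $l\in H^0$ such that $(e,l,d)\preceq(e,l,c_k)$ for all $k$. Then $d\le_ec$, so $c\in H_e$.

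Let $\dot b\in V'$ be an $\E\times\C^1$-name for $b$, and work below a condition forcing that it is a cofinal branch. Below $e$, the filter $G$ is computed from $g$, $H^0$ and $H_e$. Apply Lemma \ref{stembranch} in $V'[H_e]$ to $\E$ below $e$ and to $\R_e$. It shows that $e$ forces over $V'[H^1]$ that $b\in V'[H_e][g]$. No $|\E|$-sequences are added. So we can mix names along a maximal antichain, and then find one $c^*\in H^1$ and names $\dot b_e\in V'$ such that for every $e$
\[
(e,c^*)\Vdash\dot b=\dot b_e[H_e][g].
\]

The set $\bigcup_{e\in g}H_e$ consists of the conditions of $\C^1$ which project into $G$, so it lies in $V'[G]$. Let $b'$ be the set of $x$ such that $(e,c)\Vdash x\in\dot b$ for some $e\in g$ and some $c\le c^*$ in this union. Clearly $b\subseteq b'$. Conversely let $(e,c)$ witness $x\in b'$. Extending $e$ within $g$, we may assume $c\in H_e$. Force with $\R_e$ below $c$ over $V'[H_e][g]$. This gives another $\C^1$-generic filter with the same $H_e$, so $x\in\dot b_e[H_e][g]=b$. Hence $b=b'\in V[G][H^0]$.

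Let $G^-$ be the part of $G$ determined by $g\times H^0$. Then $H^0$ is generic over $V[G^-][H^1]\supseteq V[G]$ for the quotient of $\E\times\C^0$ over $G^-$. This quotient is $\eta_m$-cc there, since $\E\times\C^0$ is $\eta_m$-cc in $V[H^1]$. So it is $\eta_m$-cc in $V[G]$, and $b\in V[G]$ by Fact \ref{branch}(2).
\end{proof}

\section{Initial hypotheses}\label{sec:hyp}

We assume the following.
\begin{enumerate}
\item $\theta$ is supercompact, and $\langle\kappa_\alpha:\alpha<\theta^+\rangle$ is an increasing sequence of supercompact cardinals above $\theta$. Let $\kappa=\kappa_0$ and $\delta=\sup_\alpha\kappa_\alpha$.
\item $j_0:V\to M_0$ witnesses that $\kappa$ is $\delta^+$-supercompact, and each $\kappa_\alpha$ is supercompact in $M_0$.
\item $\theta$ and the $\kappa_\alpha$ are indestructibly supercompact.
\end{enumerate}
These are among the hypotheses of \cite[Section 5.1]{Six}. It is shown there that (3) can be added to (1) and (2) by forcing, and that they are consistent relative to a cardinal which is both supercompact and huge.

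\subsection{Selecting $\rho$}

For each $\alpha<\theta^+$ of cofinality $\omega$ fix a cofinal $y_\alpha\subseteq\alpha$ of order type $\omega$. By Theorem \ref{singular} there are $\rho<\theta$ and a stationary set $\mathcal S$ of such $\alpha$ for which the ladder $\langle\kappa_\beta:\beta\in y_\alpha\rangle$ is $\rho$-good. We fix them, and say simply \emph{good}.

Being supercompact, being a Laver function and being good are $\Pi_2$ properties. Each $V_{\kappa_\alpha}$ is $\Sigma_2$-elementary in both $V$ and $M_0$. So these properties are absolute between $V$ and $M_0$ for objects in $V_\delta$. By reflection there are good ladders arbitrarily high below $\kappa$.

For $\theta\le\tau<\kappa$ choose three good ladders $a(\tau),b(\tau),c(\tau)$, with Laver functions for their entries. The first lies above $\tau$, and each of the others lies above the supremum of the one before. Call the suprema $\nu^a(\tau),\nu^b(\tau),\nu^c(\tau)$, and make $\nu^c(\tau)$ as small as possible. Apply $j_0$ to this choice and evaluate at $\kappa$, to define $a(\kappa),b(\kappa),c(\kappa)$ and their Laver functions. By minimality they lie in $V_\delta$, so they have the same properties in $V$.

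Let $Y$ be the set of inaccessible $\tau\in(\theta^+,\kappa)$ which are closed under $\nu^c$, and let $\tau_0=\min Y$. Note that $\kappa\in j_0(Y)$.

\subsection{A closed sequence of good cardinals}

Fix $\alpha_0$ with $\kappa_{\alpha_0}>\nu^c(\kappa)$. Let $\Z$ consist of the subsets of $\theta^+\setminus\alpha_0$ of size at most $\rho$, ordered by end-extension. It is $<\rho^+$-complete and adds a cofinal $z\subseteq\theta^+$ of order type $\rho^+$. Let $\bar z$ be the closure of $z$ in $\theta^+$.

In $V[z]$ we define a relative of the club shooting posets with finite conditions due to Baumgartner and to Abraham and Shelah \cite{AS}. A condition in $\J$ is a pair $(a,N)$ such that:
\begin{itemize}
\item $a\subseteq z$ is a finite union of tails of sets $y_\alpha$ with $\alpha\in\mathcal S$;
\item $N$ is a finite union of open intervals with endpoints in $\bar z$;
\item $a\cap N=\emptyset$.
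\end{itemize}
Conditions are extended by enlarging both coordinates. Let $\E_0=\Z*\J$. It has size $\theta^+$.

\begin{lemma}\label{club}
If $\D$ is $<\rho^+$-complete and $\zeta$ is any cardinal, then $\E_0\times\Add(\omega,\zeta)\times\D$ is $\rho$-admissible.
\end{lemma}

\begin{proof}
We force with $\Z\times\D$, below the relevant part of the given condition. First we show that
\[
\mathcal S'=\{\alpha\in\mathcal S:z\text{ contains a tail of }y_\alpha\}
\]
is stationary in $\theta^+$ in the extension. Fix a name for a club and a condition. Take a continuous $\in$-chain $\langle M_i:i<\theta^+\rangle$ of elementary submodels of size $\theta$ containing them, with $\delta_i=M_i\cap\theta^+\in\theta^+$. Choose $\alpha\in\mathcal S$ with $\delta_\alpha=\alpha$, and $\langle i_n\rangle$ increasing to $\alpha$. Build a decreasing sequence of conditions $d_n\in M_{i_n}$. To get $d_{n+1}$, first append the finitely many points of $y_\alpha\cap[\delta_{i_n},\delta_{i_{n+1}})$ to the $\Z$-coordinate. Then extend inside $M_{i_{n+1}}$ to force some ordinal above $\delta_{i_n}$ into the club. A lower bound forces $\alpha$ into both the club and $\mathcal S'$.

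Work in the extension, where $\bar z$ is a club of order type $\rho^+$. Index the given names by $\mathcal S'$, in increasing order. For each large $\alpha\in\mathcal S'$ extend the rest of the given condition by adding a tail of $y_\alpha$. Extend further to $(a_\alpha,N_\alpha,c_\alpha)$ deciding $\dot n_\alpha$, where $c_\alpha$ is the Cohen part. No interval of $N_\alpha$ contains a final segment of $\alpha$. So there is $\gamma_\alpha\in z\cap\alpha$ such that on $[\gamma_\alpha,\alpha)$ the set $a_\alpha$ agrees with $y_\alpha$ and $N_\alpha$ is empty.

For each $\gamma$ there are at most $\rho$ possibilities for $(a_\alpha\cap\gamma,N_\alpha\cap\gamma)$. By Fodor's lemma and the $\Delta$-system lemma there is an unbounded $I\subseteq\mathcal S'$ on which $\gamma_\alpha=\gamma$, this pair and the value of $\dot n_\alpha$ are constant, and the $c_\alpha$ are pairwise compatible. We may also arrange that for each $\beta\in I$, the union of the sets $a_\alpha\cup N_\alpha$ for $\alpha\in I\cap\beta$ is bounded in $\beta$.

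For $\alpha<\beta$ in $I$, the only possible obstacle to compatibility is that $y_\beta$ meets $N_\alpha\setminus\gamma$. The sets $N_\alpha\setminus\gamma$ are pairwise disjoint, and $y_\beta$ has finitely many points below any bound less than $\beta$. So each $\beta$ conflicts with only finitely many $\alpha\in I\cap\beta$. Enumerate $I$ in type $\rho^+$, use Fodor's lemma to make this finite set constant, and discard it. The remaining conditions are pairwise compatible, as required.
\end{proof}

Let $V_1$ be an extension of $V$ by $\E_0$, and let $w$ be the union of the sets $a$ in the $\J$-generic filter.

\begin{lemma}\label{w}
The set $w$ is cofinal in $\theta^+$ and has order type $\rho^+=\omega_1^{V_1}$. Each limit point $\alpha<\theta^+$ of $w$ lies in $\mathcal S$, and a condition in the generic filter forces $w$ to contain a fixed tail of $y_\alpha$. Every countable set of ordinals in $V_1$ is covered by a set in $V$ of size $\rho$.
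\end{lemma}

\begin{proof}
Since $\mathcal S'$ is unbounded, so is $w$, and thus $w$ has order type $\rho^+$. Let $\alpha$ be a limit point of $z$. If $\alpha$ is not a limit point of $a$, we can add a final segment of $\alpha$ to $N$. This gives the second assertion. All limit points of $w$ therefore have cofinality $\omega$, so $\omega_1^{V_1}\ge\rho^+$. Equality holds by Lemma \ref{club}. The covering follows because $\Z$ adds no $\rho$-sequences, while $\J$ has size $\rho^+$ and keeps $\rho^+$ regular.
\end{proof}

As $\E_0$ is small, $j_0$, the supercompact cardinals above $\theta$ and their Laver functions all lift to $V_1$. From now on we work over $V_1$.

\section{The preparation and the interleaved posets}\label{sec:prep}

\subsection{The blocks}

Say that a block \emph{follows} a block $\bc$ if its $\mu_1$ is the successor of the supremum of the ladder of $\bc$, its base consists of $\bc$ and the base of $\bc$, and its $\eps_0$ and $X_0'$ are the $\eps_3$ and $X_{\mu_3}$ of $\bc$.

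\emph{The initial forcing.} Let $\bc_*$ be the block with empty base, $\mu_1=\omega_1$, $\eps_0=\omega$ and ladder $c(\theta^+)$. Let $\ba_*$ follow $\bc_*$, with ladder $a(\tau_0)$. Let $\I$ be the iteration made of these two blocks.

\emph{The preparation.} The iteration $\LL$ has a stage for each $\tau\in Y\cup\{\kappa\}$. Let $L_\tau$ be the set of coordinates of the earlier stages, and define two blocks:
\[
\begin{array}{c|ccccc}
 &\text{base}&\mu_1&\text{ladder}&\eps_0&X_0'\\ \hline
\bb(\tau)&L_\tau&\nu^a(\tau)^+&b(\tau)&\tau&L_\tau\\
\bc(\tau)&L_\tau\cup\bb(\tau)&\nu^b(\tau)^+&c(\tau)&\eps_1\text{ of }\bb(\tau)&L_\tau
\end{array}
\]
Stage $\tau$ consists of $\bb(\tau)$, levels $0$ and $1$ of $\bc(\tau)$, and some \emph{extra} Cohen coordinates. There is one extra coordinate for each index in the interval $[\mu_2,\mu_3)$ of $\bc(\tau)$. It has the same type and memory as the $a_\alpha$ on level $0$ of $\bc(\tau)$. The extra coordinates are remembered only by later stages of $\LL$.

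\emph{The interleaved posets.} For $\tau<\tau^*$ in $Y\cup\{\kappa\}$, let $\ba(\tau,\tau^*)$ follow $\bc(\tau)$, with ladder $a(\tau^*)$. Let $\Q(\tau,\tau^*)$ be the poset, in the extension by $\LL$, which adds the levels $k\ge2$ of $\bc(\tau)$ and the block $\ba(\tau,\tau^*)$. We give it the separative order. Its conditions have rank below $\nu^a(\tau^*)+\omega$.

\emph{The upper blocks.} Divide $\{\kappa_\beta:\beta\in w\}$ into $\omega_1$ consecutive ladders, and attach a block to each. Its $\mu_1$ is the successor of the supremum of $\nu^c(\kappa)$ and the earlier ladders. Its base consists of $\bc(\kappa)$, the base of $\bc(\kappa)$ and all earlier upper blocks. Its $\eps_0$ and $X_0'$ are the $\eps_3$ and $X_{\mu_3}$ of $\bc(\kappa)$.

Let $\PP$ be the iteration made of $\LL$, the remaining levels of $\bc(\kappa)$ and the upper blocks. Let $G$ be $\PP$-generic and $W=V_1[G]$. For $\vec\tau=\langle\tau_0<\dots<\tau_n\rangle$ from $Y$, the poset
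\[
\PP(\vec\tau)=\PP*\Bigl(\I\times\prod_{i<n}\Q(\tau_i,\tau_{i+1})\Bigr)
\]
is also an iteration with memory. The \emph{main blocks} of $\PP(\vec\tau)$ are $\bc_*$, $\ba_*$, and $\bb(\tau_i),\bc(\tau_i),\ba(\tau_i,\tau_{i+1})$ for $i<n$. The main blocks of $\PP$ are $\bb(\kappa)$, $\bc(\kappa)$ and the upper blocks.

\begin{lemma}\label{inspect}
In either iteration, consider a main block and $\lambda=\mu_{k+2}$. Then $\lambda$ is a cut, and the coordinates of type less than $\mu_{k+3}$ form an iteration satisfying (H1) and (H2). Also, $\Q(\tau,\tau^*)$ adds no sequences to $W$ of length less than the $\mu_2$ of $\bc(\tau)$.
\end{lemma}

\begin{proof}
We locate the coordinates which are not in the block at hand but have types in its range. The stages of $\LL$ strictly between $\tau_i$ and $\tau_{i+1}$ have their types in the interval $(\mu_1,\mu_2)$ of $\ba(\tau_i,\tau_{i+1})$, and fewer than $\mu_2$ coordinates. The others are Cohen coordinates on level $0$ of later blocks, or extra coordinates. Those of $\bb(\tau)$ and $\bc(\tau)$ have their types in the interval $(\mu_1,\mu_2)$ of the preceding block, and memory $L_\tau$. The rest have the type $\eps_3$ and the memory $X_{\mu_3}$ of a block $\bc$.

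It follows that $\lambda$ is a cut and that (H2) holds. It also follows that a coordinate with type in $[\lambda,\mu_{k+3})$ is either a $u_\alpha$ of level $k+1$ or a Cohen coordinate with memory $X_\lambda$. This gives (H1). Finally, the $\mu_2$ of $\bc(\tau)$ is a cut and is below all the types of $\Q(\tau,\tau^*)$, so Lemma \ref{cuts} applies.
\end{proof}

\subsection{Measures and a guiding generic}

From now on $\langle\lambda_n\rangle=b(\kappa)$ and $\nu=\nu^b(\kappa)$. We write $\eps$ and $\Lambda$ for the $\eps_0$ and $\mu_3$ of $\bc(\kappa)$, so that
\[
\kappa<\nu^a(\kappa)<\eps<\lambda_0<\nu<\Lambda.
\]
By Lemma \ref{cuts}, all $\nu^+$-sequences in $W$ lie in $V_1[G_\LL]$. For $x\in P_\kappa(\lambda_n)$ write $\kappa(x)=x\cap\kappa$.

The next proof follows \cite[Section 7.3]{Six}. It uses Magidor's partial master conditions \cite{Ma}, and Woodin's idea of prescribing values of generic functions as in \cite{GS}.

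\begin{lemma}\label{guide}
In $W$ there is a normal measure on $P_\kappa(\nu^+)$, with projections $U_n$ to $P_\kappa(\lambda_n)$, and there are families $\mathcal K_n$ of functions $F$ with $F(x)\in\Q(\kappa(x),\kappa)$, all lying in $V_1[G_{<\Lambda}]$, such that:
\begin{enumerate}
\item For $\tau\in Y$, the $U_n$-ultraproduct of the posets $\Q(\tau,\kappa(x))$ is $\Q(\tau,\kappa)$.
\item Fewer than $\kappa$ members of $\mathcal K_n$ have a lower bound modulo $U_n$ in $\mathcal K_n$.
\item If $O_x\subseteq\Q(\kappa(x),\kappa)$ is open for each $x$, there is $F\in\mathcal K_n$ such that either $F(x)\in O_x$ for $U_n$-many $x$, or $F(x)$ has no extension in $O_x$ for $U_n$-many $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j:V_1\to M$ be the limit of the ultrapowers by the measures on $P_\kappa(\eta)$, $\eta<\Lambda$, derived from $j_0$. Then $M$ is closed under $<\Lambda$-sequences, $j[\Lambda]$ is cofinal in $j(\Lambda)$, and $|j(\Lambda)|=\Lambda$. The factor map fixes all ordinals below $\Lambda$ and has $\Lambda$ in its range. So it fixes $\Lambda$, and $j(\LL)$ agrees with $\LL$ up to and including stage $\kappa$.

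In $M$, add to $j(\LL)$ the coordinates of $\Q_\infty=j(\tau\mapsto\Q(\tau,\kappa))(\kappa)$. The coordinates of type less than $\Lambda$ are those of $\LL$, together with the $a_\alpha$ on level $2$ of the version of $\bc(\kappa)$ in $M$. There are $\Lambda$ of the latter, and they have the same type and memory as the true ones. So $G_{<\Lambda}$ supplies a filter for this part which is generic over $V_1$. Let $\C\in M$ be the term product of the other coordinates. In $M$ it is $j(\Lambda)$-cc and has size $j(\Lambda)$. So in $V_1$ it is $<\Lambda$-closed, and only $\Lambda$ of its maximal antichains lie in $M$.

Let $D_\alpha$ be the set of coordinates of stage $\kappa$ with index below $\alpha$. For a coordinate $\eta$ of stage $j(\kappa)$, let $m(\eta)$ name the greatest lower bound of $\{j(p)(\eta):p\in G_\LL\}$ if that set is directed, and the top element otherwise. This makes sense because $\mem(\eta)$ includes all of $\LL$. For $\alpha<\Lambda$ the restriction $m\rest j(D_\alpha)$ depends only on $j\rest\C_{D_\alpha}\in M$. So it is a condition in $\C$.

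We strengthen $m$ slightly. Stage $\kappa$ has $\Lambda$ Cohen coordinates $\xi$ of type $\eps$ among the extra ones. Use them to enumerate $j(\eps)$ as $\langle\gamma_\xi\rangle$. Let $\zeta=\sup j[\eps]<j(\eps)$. The function named by $m(j(\xi))$ has domain inside $\zeta$, and we add to it the pair $(\zeta,\gamma_\xi)$.

Each maximal antichain of $\C$ in $M$ uses only coordinates of stage $j(\kappa)$ which lie in some $j(D_\alpha)$. So we can build in $V_1$ a decreasing $\Lambda$-sequence which generates a $\C$-generic filter over $M$. At each step we increase $\alpha$ as needed, adjoin the new part of $m\rest j(D_\alpha)$, and meet the next antichain without using coordinates of stage $j(\kappa)$ outside $j(D_\alpha)$.

Together with $G_{<\Lambda}$ this yields $G^*\in V_1[G_\LL]$ which is $j(\LL)$-generic over $M$, and $K\in V_1[G_{<\Lambda}]$ which is $\Q_\infty$-generic over $M^*=M[G^*]$. We have $j[G_\LL]\subseteq G^*$, by induction on $\eta$: if the inclusion holds on $\mem(\eta)$, then the set defining $m(\eta)$ is directed. So $j$ lifts to $j^*:V_1[G_\LL]\to M^*$.

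Derive the measures from $j^*$. They remain normal measures in $W$. Item (1) holds because $\Q(\tau,\kappa)$ is computed correctly in $M^*$, and its conditions lie in a rank initial segment of $V_1$ of size less than $\eps$. Write $[F]=j^*(F)(j[\lambda_n])$, and let $\mathcal K_n=\{F:[F]\in K\}$.

If $f_\xi$ is the generic function added at $\xi$, then $\gamma_\xi=[x\mapsto f_\xi(\sup(x\cap\eps))]$. So every ordinal below $j(\eps)$ has the form $[F]$. The union of the posets $\Q(\tau,\kappa)$ has size less than $\eps$, so every element of $\Q_\infty$ has this form too. Now (2) follows from the genericity of $K$, the distributivity of $\Q_\infty$ and the closure of $M^*$. For (3), $K$ has an element which either lies in the open set $[x\mapsto O_x]\in M^*$ or has no extension in it.
\end{proof}

\section{Prikry forcing}\label{sec:prikry}

\subsection{Defining the forcing}

Work in $W$. A \emph{stem of length $n$} is a sequence
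\[
h=\langle q_0,x_0,q_1,x_1,\dots,q_n,x_n,q\rangle
\]
with the following entries. First, $x_0=\tau_0$ and $q_0\in\I$. For $1\le i\le n$ we have $x_i\in P_\kappa(\lambda_i)$, $\tau_i=\kappa(x_i)\in Y$, $\tau_{i-1}<\tau_i$ and $q_i\in\Q(\tau_{i-1},\tau_i)$. Finally $q\in\Q(\tau_n,\kappa)$. We write $h=s^\frown q$ and call $s$ the \emph{lower part}. A \emph{direct extension} of a stem or lower part keeps the $x_i$ and strengthens the other entries. A stem \emph{extends} $h$ if it is a direct extension of $h$, or is longer and begins with a direct extension of $s$.

Let $\mathcal F_h$ be the filter generated by the sets of stems
\[
\{s^\frown\langle q',y,r\rangle:y\in A,\ q'\le f(y),\ r\le F(y)\},
\]
where $A\in U_{n+1}$, $f$ represents $q$ modulo $U_{n+1}$, and $F\in\mathcal K_{n+1}$. It is $\kappa$-complete. A set $\mathcal T$ of stems is \emph{full} if it is closed under direct extension and includes a member of $\mathcal F_h$ for every $h\in\mathcal T$.

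A condition in $\bar\PP$ is a pair $(h,\mathcal T)$ where $\mathcal T$ is full, $h\in\mathcal T$, and all members of $\mathcal T$ extend $h$. We order conditions by inclusion of $\mathcal T$. Every $h'\in\mathcal T$ is the stem of an extension of $(h,\mathcal T)$, obtained by keeping the members which extend $h'$.

There are at most $\lambda_n$ stems of length at most $n$. Fewer than $\kappa$ conditions with the same stem have a lower bound with that stem, given by intersection. So $\bar\PP$ is $\nu$-stemmed. It lies in $V_1[G_{<\Lambda}]$. It adds sequences $\langle x_n\rangle$ and $\langle\tau_n\rangle$, and for each $n$ a generic filter for $\I\times\prod_{i<n}\Q(\tau_i,\tau_{i+1})$. Our final model is $W[\bar\PP]$.

\subsection{The Prikry lemma}

For a full set $O$ let $O^{(0)}=O$, and let $O^{(k+1)}$ be the set of $h$ such that $O^{(k)}$ includes a member of $\mathcal F_h$. These sets are closed under direct extension.

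\begin{lemma}\label{prikry}
Let $O_i$ be full for $i<\gamma$, where $\gamma<\kappa$. Suppose that every condition has an extension with stem in some $O_i$. Then every stem has a direct extension in some $O_i^{(k)}$.
\end{lemma}

\begin{proof}
Let $B$ be the set of stems with no such direct extension. We show that $B$ is full. It must then be empty, since otherwise it would give a condition all of whose extensions have stems in $B$.

Let $h=s^\frown q\in B$, and let $f$ represent $q$. Let $\Omega_y$ be the set of $r\in\Q(\kappa(y),\kappa)$ such that $s'^\frown\langle q',y,r\rangle\in O_i^{(k)}$ for some $i$, $k$, $q'\le f(y)$ and direct extension $s'$ of $s$. This set is open. Take $F$ from Lemma \ref{guide}(3).

Suppose that $F(y)\in\Omega_y$ for almost all $y$. By $\kappa$-completeness we may assume that the witnesses $i,k,s'$ do not depend on $y$. The witnesses $q'$ represent some $q^*\le q$, and $s'^\frown q^*\in O_i^{(k+1)}$. This contradicts $h\in B$. So for almost all $y$, $F(y)$ has no extension in $\Omega_y$. Then $f$ and $F$ define a member of $\mathcal F_h$ which is contained in $B$.
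\end{proof}

Let $O_\varphi$ be the set of stems of conditions forcing $\varphi$. It is full. If $h\in O_\varphi^{(1)}$, there is a condition with stem $h$ all of whose longer stems lie in $O_\varphi$. Each of its extensions is compatible with a condition forcing $\varphi$, so $h\in O_\varphi$. Hence $O_\varphi^{(k)}\subseteq O_\varphi$ for all $k$, and every stem has a direct extension in $O_\varphi\cup O_{\neg\varphi}$.

\begin{lemma}\label{bounded}
If $\gamma$ is below the $\mu_2$ of $\bc(\tau_n)$, then every subset of $\gamma$ in $W[\bar\PP]$ lies in the extension of $V_1$ by $\PP(\tau_0,\dots,\tau_n)$.
\end{lemma}

\begin{proof}
We may work below a condition $(s^\frown q,\mathcal T)$ of length $n$. Indeed, a later stage can be used in its place, and by Lemma \ref{cuts} the later interleaved posets add no subsets of $\gamma$. Let $\dot x$ name a subset of $\gamma$. For $\alpha<\gamma$ and $s'$ directly extending $s$, consider the set of $q'\le q$ such that for some direct extension $s''$ of $s'$, a condition with stem $s''^\frown q'$ decides $\alpha\in\dot x$. This set is dense and open. The number of pairs $(\alpha,s')$ is below the $\mu_2$ of $\bc(\tau_n)$, so by Lemma \ref{inspect} some $q^*$ lies in all these sets.

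For each pair $(\alpha,s'')$ such that a condition with stem $s''^\frown q^*$ decides $\alpha\in\dot x$, fix one such condition. Keep those members of $\mathcal T$ which extend $s^\frown q^*$ and which, for each such pair, belong to the chosen condition once their initial part is replaced by $s''$. By $\kappa$-completeness this gives a condition. It forces that $\dot x$ can be read off from the generic filter on the lower parts.
\end{proof}

\begin{corollary}\label{cards}
In $W[\bar\PP]$ the cardinal $\kappa$ is strong limit, $\kappa=\aleph_{\omega^2}$, $\nu^+=\kappa^+$ and $\delta=\aleph_{\omega_1}$. The uncountable regular cardinals below $\delta$ are the $\mu_k$ of the blocks
\[
\bc_*,\ \ba_*,\ \bb(\tau_n),\ \bc(\tau_n),\ \ba(\tau_n,\tau_{n+1})\ \ (n<\omega),\quad\bc(\kappa),
\]
and of the upper blocks.
\end{corollary}

\begin{proof}
Below $\kappa$, apply Lemmas \ref{bounded}, \ref{inspect} and \ref{cuts}. The blocks listed there form an $\omega$-sequence, each beginning at the successor of the supremum of the one before. By density $\nu=\bigcup_nx_n$, so $\nu$ has cardinality $\kappa$. Above $\nu$, use the $\nu^+$-cc of $\bar\PP$ and the fact that there are $\omega_1$ upper blocks.
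\end{proof}

\section{The tree property in the final model}\label{sec:final}

\subsection{Double successors}

Let $\lambda=\mu_{k+2}$ in one of the blocks of Corollary \ref{cards}.

Suppose that $\lambda<\kappa$. By Lemmas \ref{bounded} and \ref{cuts}, all subsets of $\lambda$ lie in the extension by the coordinates of type less than $\mu_{k+3}$ of some $\PP(\vec\tau)$. Lemma \ref{inspect} gives (H1) and (H2). For (H3), take $\chi=\chi_0=\mu_{k+1}$ if $k\ge1$ or the block is $\bc_*$. Otherwise take for $\chi=\chi_0$ an entry above $\eps_0$ of the ladder of the preceding block. Theorem \ref{double} applies with trivial $\SSS$.

Suppose that $\lambda>\kappa$. Then $\bar\PP$ and all nice $\bar\PP$-names for subsets of $\lambda$ lie in $V_1[G_{<\mu_{k+3}}]$. We apply Theorem \ref{double} in this model, with $\SSS=\bar\PP$ and $\sigma=\nu$. Unless $\lambda$ is the $\mu_2$ of $\bc(\kappa)$, there is a cut $\chi=\chi_0$ with $\max(\nu,\eps_k)<\chi\le\mu_{k+1}$. In the remaining case the only coordinates outside $X^+$ are the extra ones of stage $\kappa$, which have type $\eps<\lambda_0$. So the second alternative of (H3) holds with $\chi_0=\lambda_0$ and $\chi=\nu^+$.

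\subsection{Successors of singulars other than $\aleph_{\omega^2}$}

Let $\nu'\ne\kappa$ be a singular cardinal of the final model below $\delta$. It is the supremum of a ladder $\langle\eta_m\rangle$ which is good in $V$. All but finitely many $\eta_m$ belong to the ladders of the blocks in Corollary \ref{cards}. When $\nu'>\nu^c(\kappa)$ this comes from Lemma \ref{w}, and we work below a condition in $\E_0$ which forces it for a fixed tail.

If $\nu'<\kappa$, all $(\nu')^+$-trees lie in the extension by some $\PP(\vec\tau)$. We use this iteration, without its coordinates of type at least $\kappa$, and trivial $\SSS$. If $\nu'>\kappa$ we use $\PP$ and $\SSS=\bar\PP$. It suffices to present this forcing, preceded by $\E_0$, as a $\rho$-configuration in $V$.

Make $\E_0$ a coordinate of type $\omega$ and index $0$ which belongs to every other memory. The upper blocks depend on $w$. So we include a coordinate for each combination of letter ($a$ or $u$), type and index which some extension of our condition forces to occur, and give it the trivial iterand when it does not occur. The memory of an upper coordinate consists of a fixed part of the lower iteration, together with the upper coordinates of no greater type whose indices are below a certain bound. That bound is determined by its own letter, type and index, so the memories are defined in $V$. Every thin set in $V_1$ is covered by a thin set in $V$. For type $\rho^+$ this is Lemma \ref{w}, and for larger types it holds because $|\E_0|=\theta^+$. So we have an iteration with memory over $V$.

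Take $m$ large, and let $X$ be the set of coordinates with type below $\eta_m$ and index below $\eta_{m+1}$. It is initial, $\SSS$ lies in the extension by $\PP_X$, and (C1) holds.

A coordinate outside $X$ of type less than $\eta_m$ is a Cohen coordinate on level $0$ of a later block, or an extra coordinate. These all have one type $t>\theta$, and their term posets have size at most $2^t$. So every $\eta_i$ with $i\le m$ is a cut for $\C_{D\setminus X}$. For $i>m$, $\eta_i$ is forced to be an entry of the ladder of one of our blocks. Hence every $u_\alpha$ of type less than $\eta_i$ which can occur has a term poset of size less than $\eta_i$, and $\eta_i$ is a cut as in Lemma \ref{inspect}. This gives (C2).

Let $\E'$ be $\E_0$ followed by the coordinates of $\bc_*$ of type less than its $\mu_2$. By Lemmas \ref{bounded} and \ref{cuts}, every subset of $\omega_1=\rho^+$ lies in the extension by $\E'$. Apart from Cohen reals, these coordinates have type at least $\rho^+$. So $\E'$ is a projection of $\E_0\times\Add(\omega,\mu_2)\times\D$ with $\D$ a $<\rho^+$-complete poset, and it is $\rho$-admissible by Lemma \ref{club}. This gives (C3). As the ladder is good, $(\nu')^+$ has the tree property.

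\subsection{The tree property at $\aleph_{\omega^2+1}$}

We follow the plan of \cite{Ne1,Si2,Six}. Work below an arbitrary $p\in\bar\PP$, and let $\dot T\in W$ name a $\nu^+$-tree with nodes in $\nu^+\times\kappa$.

\begin{lemma}\label{first}
There are $m_0$ and an unbounded $I\subseteq\nu^+$ in $W$ such that the orders $<_h$, for $h$ of length $m_0$, form a system on $I$.
\end{lemma}

\begin{proof}
Let $i:W\to N$ be the ultrapower by the measure on $P_\kappa(\nu^+)$, and let $p$ have length $n$. Since this measure projects to $U_{n+1}$, the condition $i(p)$ contains a stem $s^\frown r$ of length $n+1$ whose last point is $i[\lambda_{n+1}]$. Its last Prikry point is $\kappa$. So $s$ has fewer than $\nu$ direct extensions, and $r$ belongs to a poset which adds no $\nu^+$-sequences to $N$.

For $\alpha<\nu^+$ let $O_\alpha$ be the set of stems of conditions which decide the predecessor of $(\sup i[\nu^+],0)$ on level $i(\alpha)$. By Lemma \ref{prikry} and distributivity there is $r^*\le r$ such that for every $\alpha$ we have $s_\alpha{}^\frown r^*\in O_\alpha^{(k_\alpha)}$, for some $k_\alpha$ and some direct extension $s_\alpha$ of $s$. Let $(s_\alpha,k_\alpha)$ be constant on an unbounded $I$, with $k_\alpha=k$. For $\alpha<\beta$ in $I$, the condition $i(p)$ contains a stem of length $m_0=n+1+k$ in $O_\alpha\cap O_\beta$. So a condition of length $m_0$ below $i(p)$ forces a relation between specific nodes on levels $i(\alpha)$ and $i(\beta)$. The lemma follows by elementarity.
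\end{proof}

Let $\PP^\flat$ consist of the coordinates of $\PP$ with type below the $\mu_2$ of $\bc(\kappa)$. Its extension contains all subsets of $\nu^+$ in $W$. In $\PP^\flat$, refine the $u_\alpha$ on level $0$ of $\bc(\kappa)$ over the base of $\bc(\kappa)$. Let $\R$ be the quotient and $W^\flat$ the refined extension of $V_1$. Thus $W^\flat\subseteq W[\R]$.

The entries of $a(\kappa)$ are cuts, and every coordinate with type below them lies in the base of $\bc(\kappa)$. So $\R$ is countably closed in $W$, by Lemmas \ref{cuts} and \ref{quot}. The model $W[\R]$ is contained in the extension of $W^\flat$ by the term product of the coordinates outside $\PP^\flat$. So by Lemma \ref{cuts}, $\R$ adds no $\nu$-sequences to $W$ and preserves $\nu^+$. By Lemma \ref{stembranch} it is therefore enough to find a cofinal branch in $W[\R][\bar\PP]$.

The refinement removed level $0$ of $\bc(\kappa)$ from all memories. Hence the refined iteration satisfies (H1)--(H3) at every large level $k$ of $\bb(\kappa)$, with $\chi=\mu_{k+1}$. So for each $\sigma<\nu$, Lemma \ref{embed} with $\lambda^*=\nu^+$ gives posets $\A_0,\A_1,\F\in W^\flat$ which add a $\sigma$-ultrafilter on $\nu^+$ over $W^\flat$. Their product has $\chi'$ copies for a cut $\chi'$ with $\sigma<\chi'<\chi$.

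By Lemma \ref{first} and Corollary \ref{nsp}, there are a stem $h$ and a cofinal $<_h$-chain $J\in W^\flat$. From now on we restrict all orders $<_s$ to $J$. For $m\ge m_0$ let $\Sigma_m$ be the set of stems of length at most $m$. Let $\mathcal G_m$ be the filter on $\Sigma_m$ generated by the sets $\mathcal T\cap\Sigma_m$, for conditions $(h,\mathcal T)$.

\begin{lemma}\label{last}
For each $m\ge m_0$ there is a sequence $\langle C_s:s\in\Sigma_m\rangle\in W^\flat$ such that each $C_s$ is a $<_s$-chain, and $\{s:x\in C_s\}\in\mathcal G_m$ for all $x$ in a tail of $J$.
\end{lemma}

\begin{proof}
Take $\A_0,\A_1,\F$ for $\sigma=\lambda_m$, and force with $\A_1\times\F$ over $W[\R]$. As in the proof of Theorem \ref{double}, Lemma \ref{core} applies to $W^\flat\subseteq W^\flat[\A_1\times\F]$. We use the nodes of $J$ as the $t_\beta$. Then $b_h=J$, so we get branches $B_s$ and a node $x_0$, with $B_h=J$.

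Let $x\in J$ be above $x_0$, and take $t_\beta$ from Lemma \ref{core}. Some condition $(h,\mathcal T)$ forces $x_0,x<t_\beta$. Then $x\in B_s$ for all $s\in\mathcal T\cap\Sigma_m$. So $S_x=\{s:x\in B_s\}$ belongs to $\mathcal G_m$.

Let $E$ be the set of $s$ such that $B_s$ is cofinal and lies in $W^\flat$. No $\lambda_m$-sequences were added, so $E$ and $\langle B_s:s\in E\rangle$ lie in $W^\flat$. If $E\notin\mathcal G_m$, then no $S_x$ is contained in $E$. The branches $B_s$ for $s\notin E$ then cover a tail of $J$. Below a condition forcing this and deciding $E$, Fact \ref{narrow} shows that one of them is cofinal and lies in $W^\flat$, which is absurd. So $E\in\mathcal G_m$. Let $C_s=B_s$ for $s\in E$, and $C_s=\emptyset$ otherwise.
\end{proof}

Work in $W[\R]$, and fix such a sequence $\langle C^m_s\rangle$ for each $m$. For $x$ in a tail of $J$, intersect countably many conditions to get $p_x=(h,\mathcal T_x)$ such that $x\in C^m_s$ for all $m\ge m_0$ and all $s\in\mathcal T_x\cap\Sigma_m$. If $q\le p_x,p_y$ has stem $s$, then $x$ and $y$ are comparable under $<_s$, so $q$ does not force $x\perp y$. Thus $p_x\wedge p_y$ forces that $x$ and $y$ are comparable. Since $\bar\PP$ is $\nu^+$-cc in $W[\R]$, Fact \ref{branch}(4) gives a condition below $p$ which forces that $T$ has a cofinal branch. By Lemma \ref{stembranch} this branch lies in $W[\bar\PP]$.

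So $\aleph_{\omega^2+1}$ has the tree property. Together with Corollary \ref{cards} and the two preceding subsections, this proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{Ab} U. Abraham, \emph{Aronszajn trees on $\aleph_2$ and $\aleph_3$}, Ann. Pure Appl. Logic 24 (1983).
\bibitem{AS} U. Abraham and S. Shelah, \emph{Forcing closed unbounded sets}, J. Symb. Log. 48 (1983).
\bibitem{Ad} W. Adkisson, \emph{Strong tree properties along many segments of successors of singulars}, arXiv:2608.07689.
\bibitem{CF} J. Cummings and M. Foreman, \emph{The tree property}, Adv. Math. 133 (1998).
\bibitem{Six} J. Cummings, Y. Hayut, M. Magidor, I. Neeman, D. Sinapova and S. Unger, \emph{The tree property on long intervals of regular cardinals}, arXiv:2505.08118.
\bibitem{GS} M. Gitik and A. Sharon, \emph{On SCH and the approachability property}, Proc. Amer. Math. Soc. 136 (2008).
\bibitem{GH} M. Golshani and Y. Hayut, \emph{The tree property on a countable segment of successors of singular cardinals}, Fund. Math. 240 (2018).
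\bibitem{Ha} Y. Hayut, \emph{The tree property up to $\aleph_{\omega^2}$}, arXiv:1605.06271.
\bibitem{La} R. Laver, \emph{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. 29 (1978).
\bibitem{Ma} M. Magidor, \emph{On the existence of nonregular ultrafilters and the cardinality of ultrapowers}, Trans. Amer. Math. Soc. 249 (1979).
\bibitem{MS} M. Magidor and S. Shelah, \emph{The tree property at successors of singular cardinals}, Arch. Math. Logic 35 (1996).
\bibitem{Mi} W. Mitchell, \emph{Aronszajn trees and the independence of the transfer property}, Ann. Math. Logic 5 (1972).
\bibitem{Ne1} I. Neeman, \emph{Aronszajn trees and failure of the singular cardinal hypothesis}, J. Math. Log. 9 (2009).
\bibitem{Ne2} I. Neeman, \emph{The tree property up to $\aleph_{\omega+1}$}, J. Symb. Log. 79 (2014).
\bibitem{Si1} D. Sinapova, \emph{The tree property at $\aleph_{\omega+1}$}, J. Symb. Log. 77 (2012).
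\bibitem{Si2} D. Sinapova, \emph{The tree property and the failure of the singular cardinal hypothesis at $\aleph_{\omega^2}$}, J. Symb. Log. 77 (2012).
\bibitem{SU} D. Sinapova and S. Unger, \emph{The tree property at $\aleph_{\omega^2+1}$ and $\aleph_{\omega^2+2}$}, J. Symb. Log. 83 (2018).
\bibitem{Un1} S. Unger, \emph{Fragility and indestructibility of the tree property}, Arch. Math. Logic 51 (2012).
\bibitem{Un2} S. Unger, \emph{Aronszajn trees and the successors of a singular cardinal}, Arch. Math. Logic 52 (2013).
\bibitem{Un3} S. Unger, \emph{The tree property below $\aleph_{\omega\cdot2}$}, Ann. Pure Appl. Logic 167 (2016).
\end{thebibliography}

\end{document}
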